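\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PGSp}{PGSp}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\bQ}{\breve{\mathbb{Q}}_p}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\ff}{\mathbf{f}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
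\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Stable reduction of Shimura varieties]{Stable reduction of compact Shimura varieties with parahoric level structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact Shimura variety of abelian type with $\mathbb{Q}$-simple adjoint group and Iwahori level at an odd prime $p$ has stable reduction in the sense of Koll\'ar, Shepherd-Barron and Alexeev. Its stable model is the known integral model, which is therefore determined by the generic fiber alone. The same holds for $p=2$ in the presence of a suitable local model diagram. At other parahoric levels the known model is usually not Gorenstein. For unitary and symplectic groups that split over an unramified extension, we construct its flip explicitly, at every parahoric level. We prove that the flip is the stable model if the group is split at $p$, or if $p$ is at least the dual Coxeter number. This bound is sharp.

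[2020 Mathematics Subject Classification: 11G18, 14G35, 14E30]
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Following Rapoport and Zink \cite{RZ}, one studies the reduction of a Shimura variety through moduli of $p$-divisible groups. The most obvious moduli problem often gives the wrong space, so one needs a way to recognize the right one. For $\GU(1,1)$ over a ramified quadratic extension of a $2$-adic field, Kirch \cite{Ki} removes the superfluous part of the naive space by his straightening condition. He justifies this by an isomorphism with Drinfeld's formal upper half plane. That isomorphism reflects an exceptional isomorphism of groups and is not available in higher dimension. But Drinfeld's formal scheme has another property, which makes sense in every dimension and treats all primes alike: its quotients by small cocompact lattices are the \emph{stable models} of their generic fibers.

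This paper shows that stability singles out the right integral model in higher dimension as well, provided the level is Iwahori. At the other parahoric levels it singles out, in general, a new model. This is obtained from the usual one by a flip, and we construct it for unitary and symplectic groups.

Several characterizations of integral models are known. There is Milne's extension property at hyperspecial level \cite{Mi}, with a variant for certain semistable models \cite{HPR}. At parahoric level there are the characterizations of Pappas \cite{Pa} and Pappas--Rapoport \cite{PR24}; see \cite{DHKZ,MW} for the existence of such models. All of these use the tower of level structures or a $p$-adic local system, whereas a stable model depends on a single algebraic variety. Stable models are not known to exist for general varieties of higher dimension in mixed characteristic. For Shimura varieties, the classical examples are curves, hyperspecial level, and quotients of Drinfeld's half spaces \cite{Mu}. The regular models of \cite{YZZ} serve a different purpose: they dominate the usual model and are not unique.
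\smallskip

Here are the precise statements. Let $k=\overline{\mathbb{F}}_p$, $W=W(k)$ and $\bQ=W[1/p]$, with Frobenius $\sigma$. Let $O$ be the ring of integers of a finite extension of $\bQ$, with uniformizer $\varpi$. A \emph{model} of a smooth projective variety $X$ over $O[1/p]$ is a normal, flat, projective $O$-scheme $\cX$ with generic fiber $X$. We write $\omega_{\cX}$ for its relative canonical sheaf.

\begin{defn}
A model $\cX$ is \emph{locally stable} if $\cX_k$ is reduced, $\omega_{\cX}$ is $\mathbb{Q}$-Cartier, and the pair $(\cX_{O'},\cX_k)$ is log canonical for every finite extension $O'|O$. It is \emph{stable} if, in addition, $\cX$ is Cohen--Macaulay and $\omega_{\cX}$ is ample.
\end{defn}

This is the usual notion \cite{Ko}, strengthened by the Cohen--Macaulay condition. Log canonicity refers to all divisorial valuations, so no resolution of singularities is involved.

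Let $\Sh_K$ be a projective Shimura variety of abelian type for a group $\mathbf{G}$ with $\mathbf{G}^{\ad}$ simple over $\mathbb{Q}$. Put $G=\mathbf{G}_{\Qp}$, and let $K=K_pK^p$ with $K_p$ parahoric and $K^p$ sufficiently small. Our theorems concern models with a local model diagram of the usual kind, which we call \emph{standard} (Definition \ref{def:standard}). For odd $p$, the models of Kisin--Pappas--Zhou \cite{KPZ} are standard, for all such $\mathbf{G}$ and $K$. For every $p$, including $p=2$, so are the flat Rapoport--Zink models for unitary groups, if the places above $p$ of the totally real field split in the CM field.

\begin{thm}\label{thm:A}
If $K_p$ is an Iwahori subgroup, then every standard model $\cS$ of $\Sh_K$ is stable.
\end{thm}

The group $G$ may be wildly ramified here. The local part of the proof applies in particular to $\GU(r,s)$ with $r+s$ even, over any ramified quadratic extension of a $2$-adic field.

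Now let $K_p$ be any parahoric subgroup. Then $\cS$ is rarely Gorenstein, by a theorem of Peng for $\GL_n$ \cite{Pe}. Assume that $G^{\ad}_{\bQ}$ is a product of copies of $\PGL_h$, or of $\PGSp_{2h-2}$, so that $h$ is the dual Coxeter number. On each factor, the level is given by a periodic chain of lattices $\Lambda_j$ with $j$ in a set $J\subseteq\mathbb{Z}$. For consecutive elements $a<b$ of $J$ there is a Cartier divisor $\delta_{ab}=0$ on $\cS$. In the PEL case, $\delta_{ab}$ is the determinant of an isogeny on the relevant summand of the Lie algebras. Let $\cS^+$ be the normalized blow-up of $\cS$ in the product of the ideals
\[
(\delta_{ab},\,p^{\,i}),\qquad 0<i<b-a,
\]
taken over one period of the chain and over all factors.

\begin{thm}\label{thm:B}
Let $\cS$ be a standard model, with $G$ as just described and $K_p$ an arbitrary parahoric subgroup.
\begin{enumerate}
\item The morphism $\cS^+\to\cS$ contracts no divisor. The model $\cS^+$ is Gorenstein and locally stable, and $\cS^+=\Proj_{\cS}\bigoplus_{m\geq0}\omega_{\cS}^{[m]}$.
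\item If $p\geq h$, or if $G^{\ad}$ is split over $\Qp$, then $\cS^+$ is the stable model of $\Sh_K$.
\end{enumerate}
\end{thm}

The bound $p\geq h$ cannot be lowered, see Remark \ref{rmk:sharp}. The two theorems have the following consequences, in which $R(\Sh_K)$ is the ring of logarithmic pluricanonical forms defined in Section \ref{sec:stable}. This ring depends only on the generic fiber.

\begin{cor}\label{cor:C}
In the situation of Theorem \ref{thm:A} put $\cS^+=\cS$. In that situation, and in the situation of Theorem \ref{thm:B}(2), the following hold over $O$ and over each of its finite extensions.
\begin{enumerate}
\item The $O$-algebra $R(\Sh_K)$ is finitely generated, and $\cS^+=\Proj R(\Sh_K)$.
\item Every isomorphism between connected components of two such Shimura varieties extends uniquely to the models $\cS^+$.
\item Every irreducible component of $\cS_k$ occurs, birationally, in the special fiber of every locally stable model of $\Sh_K$. In particular, a connected component of $\cS$ with reducible special fiber has no smooth projective model over any finite extension.
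\end{enumerate}
\end{cor}

The proofs have three ingredients. First, at Iwahori level the components of the special fiber of the local model are Schubert varieties. We perturb the boundary by a vertical divisor and apply the inversion of adjunction of \cite{BMP}, a tool that Cass and Louren\c{c}o \cite{CL} used for Witt vector Schubert varieties. Second, at Iwahori level the canonical sheaf for $\GL_n$ is the product of the Hodge line bundles of all members of the chain. When a member is missing, we replace its Hodge bundle by the sum of suitable multiples of the two neighboring ones. This leads to $\cS^+$. The divisors $\delta_{ab}$ were used for a different purpose by Pappas and Rapoport \cite{PR26}. Third, we need an ampleness criterion valid at all primes. Its shape is familiar from the work of Tian--Xiao \cite{TX} and Yang \cite{Ya} on Hilbert modular and $\mathrm{U}(2)$ Shimura varieties. We prove it by comparing two filtrations on the cokernel of a high power of Frobenius.

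Our results leave several cases open. We do not treat non-compact Shimura varieties or levels deeper than Iwahori. For non-Iwahori level we do not treat groups outside Theorem \ref{thm:B}, or the non-split case with $p<h$. We also construct no new local model diagrams, so for ramified unitary groups at $p=2$ the existence of a standard model is a hypothesis.
\smallskip

Section \ref{sec:prelim} collects what we need on stable models, local models and their relation to Shimura varieties. Sections \ref{sec:iw} and \ref{sec:par} prove Theorems \ref{thm:A} and \ref{thm:B}. Both use the ampleness criterion, whose proof is independent of them and is given in Section \ref{sec:ample}.

\section{Preliminaries on stable models and local models}\label{sec:prelim}

\subsection{Logarithmic forms}\label{sec:stable}

Let $X$ be smooth and projective over $O[1/p]$, and let $s\in H^0(X,\omega_X^m)$. If $D$ is a vertical prime divisor on a normal proper $O$-scheme $\mathcal{Y}$ birational to $X$, put
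\[
A_D(s)=\ord_D(s)+m(1-\ord_D\varpi),
\]
where $s$ is viewed as a rational section of $\omega_{\mathcal{Y}}^{[m]}$. This depends only on the valuation $D$. Let $R(X)_m$ be the module of those $s$ with $A_D(s)\geq0$ for all $D$, and let $R(X)=\bigoplus_m R(X)_m$. We recall a standard fact.

\begin{lem}\label{lem:ring}
Let $\cX$ be a locally stable model of $X$. If $\omega_{\cX}^{[m]}$ is invertible, then $R(X)_m=H^0(\cX,\omega_{\cX}^{[m]})$. If $\cS$ is a stable model of $X$, then $\cS=\Proj R(X)$, and every component of $\cS_k$ defines the same valuation as some component of $\cX_k$.
\end{lem}

\begin{proof}
Write $s=fe$, where $e$ generates $\omega_{\cX}^{[m]}$ at the center of $D$. Then
\begin{equation}\label{eq:disc}
A_D(s)=\ord_D(f)+m\,a(D),
\end{equation}
where $a(D)\geq 0$ is the log discrepancy of $D$ for $(\cX,\cX_k)$. It vanishes for the components of $\cX_k$. This gives the first two claims.

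Suppose that a component $D$ of $\cS_k$ does not occur on $\cX$. Then the centers on $\cS$ of the components of $\cX_k$ do not contain $D$. For $m$ large and divisible, choose $s\in H^0(\cS,\omega_{\cS}^{[m]})$ vanishing on all these centers but not on $D$. By \eqref{eq:disc} for $\cS$, the form $s$ vanishes along $\cX_k$. So $s/\varpi\in R(X)_m$, which is absurd.
\end{proof}

Thus Corollary \ref{cor:C} follows from the two theorems.

\subsection{Local models}\label{sec:lm}

Let $G$ be a reductive group over $\Qp$ and $\mu$ a minuscule coweight. We assume throughout that $G^{\ad}_{\bQ}$ has no ramified odd unitary factor if $p=2$, and no triality factor if $p=3$. Let $\cG$ be the parahoric group scheme of a $\sigma$-stable open facet $\ff$ in the building of $G^{\ad}_{\bQ}$. This facet is a product of simplices, one for each simple factor. We use the letter $s$ for the vertices of these simplices.

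Let $M$ be the local model, extended to a ring $O$ containing the integers of the reflex field, and let $d$ be its relative dimension. It is a $\cG$-equivariant model of the flag variety of $\mu$. It is functorial in $(\cG,\mu)$, depends only on the adjoint datum, and is compatible with products \cite{AGLR}. We use the following facts from \cite[Thm.\ 1.2, \S\S4--5]{FHLR}.

\begin{itemize}
\item[(M1)] $M$ is Cohen--Macaulay. The scheme $M_k$ is reduced and is the union of the Schubert varieties $X_w$, with $w$ in the $\mu$-admissible set. The Schubert cells are the $\cG_k$-orbits. The maximal ones have dimension $d$ and contain the translations $t_\lambda$, where $\lambda$ runs through the relative Weyl group orbit of the image of $\mu$.
\item[(M2)] The $X_w$ are normal and compatibly Frobenius split, and their intersections are reduced.
\item[(M3)] $\Pic(M)=\Pic(M_k)$ has a basis $(L_s)$, indexed by the vertices $s$ of the factors on which $\mu$ is non-trivial. The bundle $L_s$ has degree $1$ on the Schubert curves of type $s$ and degree $0$ on those of other types. On the generic fiber of its factor it restricts to $\cO(c_s)$, where $c_s>0$ is its central charge.
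\end{itemize}

Here $\cO(1)$ comes from the basic line bundle on the affine Grassmannian. The canonical bundle of that generic fiber is $\cO(-h_s)$, where $h_s$ is the dual Coxeter number of the absolute type of the factor. At Iwahori level, a character $\chi$ of $\cG_k$ defines a line bundle $L_\chi$ of central charge $0$. Its degree on curves of type $s$ is $\langle\chi,\alpha_s^\vee\rangle$, where $\alpha_s^\vee$ is the coroot of the corresponding rank one reductive quotient. Hence
\begin{equation}\label{eq:coroots}
\sum_s c_s\alpha_s^\vee=0
\end{equation}
on each factor.

Let $\mathbb{A}$ be the rational affine span of $\ff$. A point $y\in\mathbb{A}$ has barycentric coordinates $y_s$, which sum to $1$ on each factor. Put
\[
H(y)=-\sum_s \frac{h_s\,y_s}{c_s}\,L_s\in\Pic(M)_{\mathbb{Q}},
\]
the sum being over the vertices in (M3). The classes $H(y)$ are exactly those that restrict to the canonical class on the generic fiber.

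\subsection{Standard models}

Suppose first that the Shimura datum is of Hodge type. Let $V$ be the symplectic representation underlying $H^1$ of the universal abelian variety. We normalize $\mu$ so that its flag variety parametrizes Hodge filtrations. Recall that $\mathbf{G}^{\ad}$ is $\mathbb{Q}$-simple and $\Sh_K$ is projective.

\begin{defn}\label{def:standard}
A model $\cS$ of $\Sh_K$ is a \emph{Hodge model} if the universal polarized abelian variety extends to an abelian scheme $A$ over $\cS$ with the following properties.
\begin{itemize}
\item[(H1)] The morphism from $\cS$ to the moduli stack of polarized abelian varieties over $O$ is finite and unramified.
\item[(H2)] The de Rham $G$-torsor extends to a $\cG$-torsor $\cP$ over $\cS$, and $H^1_{\mathrm{dR}}(A)=\cP\times^{\cG}\Lambda$ for a lattice $\Lambda\subset V_{\Qp}$. The map $M\to\Gr(\Lambda)$ is a closed immersion, and the Hodge filtration defines a smooth morphism $q\colon\cP\to M$.
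\item[(H3)] Over any perfect scheme $Z\to\cS_k$, the torsor $\cP$ lifts to a $\cG$-torsor over $W(\cO_Z)$. The associated $G$-torsor has a Frobenius whose relative position is given by $q$.
\end{itemize}
A model of a Shimura variety of abelian type is \emph{standard} if each connected component has a finite \'etale cover that is a component of a Hodge model with the same adjoint datum and the same facet.
\end{defn}

In (H3), the perfection of $M_k$ is regarded as the admissible locus in the Witt vector affine flag variety.

\begin{rmk}
For $p>2$ and a very good Hodge embedding, (H1) and (H2) are provided by \cite[\S7.1]{KPZ}: the complete local rings of $\cS$ are quotients of universal deformation rings. The passage to the connected group scheme $\cG$ and (H3) are provided by \cite[App.\ A]{DHKZ}. The models of abelian type in \cite[\S7.2]{KPZ} are built from these by free quotients of connected components, so they are standard for a suitable $O$.

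For the Rapoport--Zink models mentioned in the introduction, the datum at $p$ is of EL type. Take for $A$ the product of the members of the isogeny chain. Then (H1)--(H3) follow from \cite[Ch.\ 3 and 6]{RZ}, together with the description of the flat closure in \cite{PR05}.
\end{rmk}

The properties asserted in Theorems \ref{thm:A} and \ref{thm:B} descend along finite \'etale covers. \emph{From now on, $\cS$ is a Hodge model.} An equivariant sheaf on $M$ pulls back to $\cP$ and descends to $\cS$.

\begin{lem}\label{lem:descent}
Let $M'\to M$ be the normalized blow-up in a $\cG$-stable vertical ideal. Assume that it contracts no divisor and that $\omega_{M'}$ is invertible. Let $\cS'$ be the normalized blow-up of $\cS$ in the descended ideal. Then $\cS'$ is \'etale locally isomorphic to $M'$, and $\omega_{\cS'}$ is the descent of $\omega_{M'}$.
\end{lem}

\begin{proof}
The two smooth maps $\cS\leftarrow\cP\to M$ have the same relative dimension. So, \'etale locally, the first has a section whose composite with $q$ is \'etale. This proves the first claim.

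Let $\cF\subset\mathcal{V}=H^1_{\mathrm{dR}}(A)$ be the Hodge filtration. Over the smooth locus of $\cS$, the Kodaira--Spencer map embeds the tangent bundle as a subbundle of $\Hom(\cF,\mathcal{V}/\cF)$, by (H1). By (H2), the descent of the tangent bundle of $M$ is another such subbundle. The two agree on the generic fiber, hence everywhere on the smooth locus. As $\cS_k$ is reduced, this identifies the two line bundles on $\cS'$ outside codimension $2$, which suffices.
\end{proof}

\section{The case of Iwahori level}\label{sec:iw}

In this section $\ff$ is an alcove. Put $L_\rho=\sum_sL_s$, an ample line bundle on $M$. Write $X_\lambda=X_{t_\lambda}$, and let $\partial X_w$ be the reduced complement of the open cell in $X_w$.

\subsection{The canonical sheaf of the local model}

The following lemma goes back to Haines \cite{Ha}.

\begin{lem}\label{lem:two}
A Schubert variety of dimension $d-1$ in $M_k$ lies on exactly two components.
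\end{lem}

\begin{proof}
Write its element as $w=t_\lambda r$, where $r$ is the reflection in an affine root with vector part $\beta$. This root is an inversion of $t_\lambda$, so $\langle\beta,\lambda\rangle\neq0$. The element $rw=t_{s_\beta\lambda}$ has length $d$, so $w<rw$. This gives two components. If $w=t_{\lambda'}r'$ for a reflection $r'$, then $r$ and $r'$ have the same linear part, so $\lambda'-\lambda\in\mathbb{R}\beta^\vee$. As $\lambda'$ and $\lambda$ have the same norm, $\lambda'\in\{\lambda,s_\beta\lambda\}$.
\end{proof}

Let $M^\circ\subset M$ be the complement of the cells of dimension at most $d-2$. Each $X_\lambda\cap M^\circ$ is smooth, by normality and homogeneity. By Lemma \ref{lem:two} and (M2), the scheme $M_k^\circ$ has only double normal crossings. So $M^\circ$ is Gorenstein, and the residue map gives
\begin{equation}\label{eq:adj}
\omega_M|_{X_\lambda\cap M^\circ}=\omega_{X_\lambda}(\partial X_\lambda)|_{X_\lambda\cap M^\circ}.
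\end{equation}
On the other hand, we have Ramanathan's formula \cite{Ra}
\begin{equation}\label{eq:ram}
\omega_{X_\lambda}(\partial X_\lambda)\cong L_\rho^{-1}|_{X_\lambda}.
\end{equation}
Its proof only uses that $X_\lambda$ is normal, and that its Demazure resolution is an iterated $\mathbb{P}^1$-bundle with sections, on whose fibers $L_\rho$ has degree $1$.

\begin{lem}\label{lem:omega}
We have $\omega_M\cong L_\rho^{-1}$.
\end{lem}

For unramified groups, the Gorenstein property follows from \cite{He,BP}, as explained in \cite{Pe}.

\begin{proof}
We may assume that $G^{\ad}_{\bQ}$ is simple. Consider the line bundle $\mathcal{N}=\omega_M\otimes L_\rho$ on $M^\circ$. By (M3), its generic fiber is a power of $\cO(1)$. So $\mathcal{N}$ or $\mathcal{N}^{-1}$ has a non-zero section $u$. We scale $u$ so that it is regular on $M^\circ$ and not identically zero on $M_k^\circ$.

By \eqref{eq:adj} and \eqref{eq:ram}, $\mathcal{N}$ is trivial on $X_\lambda\cap M^\circ$, and all regular functions on this variety are constant. So on each component, $u$ is zero or nowhere zero. The scheme $M_k$ is connected and Cohen--Macaulay, hence $M_k^\circ$ is connected. Thus $u$ has no zero on $M_k^\circ$. The closure of a horizontal divisor meets $M_k$ in dimension $d-1$, so $u$ has no zero on $M^\circ$. The lemma follows by normality.
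\end{proof}

\subsection{Log canonicity}

A normal integral scheme $Y$ is \emph{globally $+$-regular} if $\cO_Y\to f_*\cO_{Y'}$ splits for every finite surjection $f\colon Y'\to Y$ with $Y'$ normal. Such a scheme, proper over $O$, is Cohen--Macaulay \cite[\S6]{BMP}. We need the following form of inversion of adjunction \cite[Cor.\ 7.5 and \S6]{BMP}.

\begin{quote}
Let $Y$ be normal, integral and projective over $O$. Let $S\subset Y_k$ be a normal prime divisor, and $B\geq0$ a $\mathbb{Q}$-divisor not containing $S$, such that $-(K_Y+S+B)$ is ample. If $S$ together with the different of $B$ is globally $F$-regular, then $(Y,S+B)$ is purely log terminal and $Y$ is globally $+$-regular.
\end{quote}

\begin{prop}\label{prop:lc}
The Iwahori local model $M$ is locally stable and globally $+$-regular.
\end{prop}

\begin{proof}
Since $O$ is arbitrary, we need not consider further base changes. Fix a component $S=X_\lambda$, and write $\partial=\partial X_\lambda$.

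The components of $\partial$ are the $X_{t_\lambda r}$ for certain reflections $r$ in inversions of $t_\lambda$. The vector parts $\beta$ of these inversions all pair with $\lambda$ to non-zero numbers of one sign. By Chevalley's formula \cite{Ku}, a trivialization of $L_\chi$ on the open cell has order along $X_{t_\lambda r}$ given by $\langle\chi,\beta^\vee\rangle$, up to a positive factor and a universal sign. Take for $\chi$ a suitable positive or negative multiple of the weight dual to $\lambda$ under an invariant scalar product. Then all these orders are positive.

The bundle $L_\chi$ has central charge $0$, so it is trivial on the generic fiber. Hence $L_\chi=\cO(E)$ for a vertical Cartier divisor $E$. After subtracting a multiple of $M_k$, we may assume that $E$ does not contain $S$. Then $E|_S$ is supported on $\partial$. The open cell is an affine space, so trivializations on it are unique up to a scalar. It follows that $E|_S$ is effective with support equal to $\partial$.

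For small rational $\varepsilon>0$, put $B=M_k-S-\varepsilon E$. This divisor is effective. By Lemma \ref{lem:omega},
\[
-(K_M+S+B)\sim_{\mathbb{Q}}L_\rho+\varepsilon E
\]
is ample. By \eqref{eq:adj}, the different of $B$ on $S$ is $\Delta=\partial-\varepsilon E|_S$, and all its coefficients lie in $(0,1)$.

By (M2), the map $\cO_S\to F^e_*\cO_S((p^e-1)\partial)$ splits for all $e$. For large $e$ we have $\lceil(p^e-1)\Delta\rceil+\partial\leq(p^e-1)\partial$. Moreover $S\setminus\partial$ is smooth and affine. By \cite[Thm.\ 3.9]{SS}, the pair $(S,\Delta)$ is therefore globally $F$-regular.

Inversion of adjunction now shows that $M$ is globally $+$-regular and that $(M,M_k-\varepsilon E)$ is purely log terminal. Letting $\varepsilon$ tend to $0$, we see that $(M,M_k)$ is log canonical.
\end{proof}

\subsection{The main theorem for Iwahori level}

We use the following result from Section \ref{sec:ample} (Theorem \ref{thm:ample}). An equivariant line bundle whose class is $H(y)$ descends to an ample line bundle on $\cS$, provided that
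\begin{equation}\label{eq:ample}
p\,y_s>y_{\sigma^{-1}s}\qquad\text{for all vertices }s.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:descent} with $M'=M$, Lemma \ref{lem:omega} and Proposition \ref{prop:lc}, the model $\cS$ is Gorenstein and locally stable, and $\omega_{\cS}$ is the descent of $L_\rho^{-1}$.

Let $y\in\ff$ be the unique point with $\sum_sy_s\alpha_s^\vee=0$ on every factor. It is fixed by $\sigma$ and has positive coordinates, so it satisfies \eqref{eq:ample}. By \eqref{eq:coroots}, $y_s$ is proportional to $c_s$ on each factor where $\mu$ is non-trivial. So on each such factor $H(y)$ is a multiple of $L_\rho$. Comparing generic fibers gives $H(y)=-L_\rho$. Hence $\omega_{\cS}$ is ample.
\end{proof}

\section{The case of arbitrary parahoric level}\label{sec:par}

\subsection{Construction of the flip}

We first work over $W$ with a single factor. The group is $\GL_n$ with $\mu=(1^r,0^{n-r})$ and $0<r<n$, or $\GSp_n$ with $n=2g$ and $r=g$. Put
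\[
\Sigma=\{0,\dots,n-1\}\quad\text{for }\GL_n,\qquad \Sigma=\{0,\dots,g\}\quad\text{for }\GSp_{2g}.
\]
In both cases $|\Sigma|=h$. For $0\leq j\leq n$, let $\Lambda_j$ be spanned by $p^{-1}e_1,\dots,p^{-1}e_j,e_{j+1},\dots,e_n$, and extend by $\Lambda_{j+n}=p^{-1}\Lambda_j$. The level is given by a non-empty $n$-periodic set $J\subseteq\mathbb{Z}$. In the symplectic case the chain is self-dual and $J=-J$. The vertices of $\ff$ correspond to $J\cap\Sigma$.

By G\"ortz \cite{Go1,Go2}, $M$ parametrizes periodic chains of exact sequences
\[
0\to\cF_j\to\Lambda_j\otimes\cO\to Q_j\to0\qquad(j\in J),
\]
with $Q_j$ locally free of rank $r$, self-dual in the symplectic case. Let $N$ be the Iwahori local model, obtained for $J=\mathbb{Z}$. The projection $N\to M$ is an isomorphism on generic fibers.

Put $\cH_j=(\det Q_j)^{-1}$. We have $\cH_{j+n}\cong\cH_j$, and $\cH_{-j}\cong\cH_j$ in the symplectic case. The bundles $\cH_j^{-1}$ with $j\in\Sigma$ form the basis of $\Pic(N)$ in (M3). So Lemma \ref{lem:omega} says that
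\begin{equation}\label{eq:omegaN}
\omega_N\cong\bigotimes_{j\in\Sigma}\cH_j .
\end{equation}

For $a\leq b\leq a+n$, let $\delta_{ab}$ and $\delta'_{ab}$ be the determinants of $Q_a\to Q_b$ and $\cF_a\to\cF_b$. We regard them as local functions, defined up to units, and write $\sim$ for equality up to a unit. Then
\[
\delta_{ab}\delta'_{ab}\sim p^{b-a},\qquad \delta_{a,a+n}\sim p^r,\qquad \cH_b=\delta_{ab}\cH_a .
\]
The last equality takes place inside the common generic fiber.

For $j\in\Sigma$, let $a\leq j<b$ be the neighboring elements of $J$. On $M$ we define
\[
\mathfrak{a}_j=(\delta_{ab},p^{j-a}),\qquad \cH_j^+=\mathfrak{a}_j\cH_a=\cH_b+p^{j-a}\cH_a .
\]
For $j\in J$ we have $\cH_j^+=\cH_j$.

\begin{defn}
The model $M^+$ is the normalized blow-up of $M$ in $\prod_{j\in\Sigma}\mathfrak{a}_j$.
\end{defn}

We use the same symbol $\cH_j^+$ for the induced line bundle on $M^+$. The parahoric group scheme $\cG$ acts on $M^+$.

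For $\GL_n$, we call \emph{blocks} the intervals $(a,b]$ between consecutive elements of $J$, taken modulo $n$. For $\GSp_{2g}$, we call blocks only those contained in $(0,g]$. The other intervals that occur in the definition of a non-trivial $\mathfrak{a}_j$ are self-dual. For them $\delta_{ab}\sim p^{(b-a)/2}$, so $\mathfrak{a}_j$ is principal. By duality, $M^+$ is the blow-up described in the introduction.

\subsection{The flip contracts no divisor}

For an admissible element $w$, let $\bar w$ be its image in the symmetric group on $\mathbb{Z}/n$.

\begin{lem}\label{lem:units}
The following hold at the generic point of $X_w\subset N$.
\begin{enumerate}
\item If $\bar w$ preserves the interval $(a,b]$, then $\delta_{ab}\sim p^u$ for an integer $u$.
\item If $\bar w(j)\neq j$, then both $\delta_{j-1,j}$ and $\delta'_{j-1,j}$ vanish.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u$ and $u'$ be the coranks of $Q_a\to Q_b$ and $\cF_a\to\cF_b$. They are constant on the cell, so we compute them at the point $w$. There $\cF_j=\mathcal{L}_j/p\Lambda_j$ for the chain of coordinate lattices $\mathcal{L}_j=w\Lambda_j$.

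The number $u$ counts the $i\in(a,b]$ for which $\mathcal{L}_b$ and $\Lambda_a$ agree in the $i$-th coordinate. The number $u'$ counts those for which $\mathcal{L}_a$ and $\Lambda_a$ agree. Exactly one of these conditions holds if $i\in\bar w((a,b])$, and both hold otherwise. Thus
\[
u+u'=b-a+\#\bigl((a,b]\setminus\bar w((a,b])\bigr).
\]
In case (2) this gives $u=u'=1$. In case (1) it gives $u+u'=b-a$. The cokernels of the two maps are killed by $p$ and locally generated by $u$ and $u'$ elements. Hence $\delta_{ab}$ divides $p^u$ and $\delta'_{ab}$ divides $p^{u'}$. Their product is $p^{u+u'}$ up to a unit, which proves (1).
\end{proof}

\begin{prop}\label{prop:small}
Every component $D$ of $M_k^+$ defines the same valuation as a component of $N_k$, and maps onto a component of $M_k$.
\end{prop}

\begin{proof}
Let $v$ be the valuation of $D$, normalized by $v(p)=1$. As $\cG$ has connected fibers, $D$ is $\cG$-stable. So the center of $v$ on $N$ is stable under the Iwahori group scheme, and equals some $X_w$. Put $c=d-\dim X_w$. This is the transcendence degree of $k(D)$ over $k(X_w)$. We claim that $c=0$.

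Choose a chain of Bruhat covers $t_\lambda>t_\lambda r_1>\dots>t_\lambda r_1\cdots r_c=w$, where the $r_l$ are reflections. Call an index $j$ \emph{moved} if $\bar w(j)\neq j$. Here $j$ runs through $\mathbb{Z}/n$ for $\GL_n$, and through $\{1,\dots,g\}$ for $\GSp_{2g}$. Each reflection moves at most two indices, so at most $2c$ indices are moved. By Lemma \ref{lem:units}, $v(\delta_{j-1,j})$ lies in the open interval $(0,1)$ if $j$ is moved. Otherwise $\delta_{j-1,j}$ is a power of $p$ times a unit at the generic point of $X_w$.

Call a block $(a,b]$ \emph{active} if it contains a moved index and $v(\delta_{ab})$ is an integer. An active block contains at least two moved indices. Let $m$ be the number of active blocks. By the definition of $M^+$, the field $k(D)$ is algebraic over the field generated by $k(X_w)$ and the residues of the $m$ functions
\begin{equation}\label{eq:ratios}
\delta_{ab}/p^{v(\delta_{ab})},\qquad (a,b]\text{ active}.
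\end{equation}
Hence $c\leq m$, while $2m\leq 2c$. So $m=c$, exactly $2c$ indices are moved, and all of them lie in active blocks.

Suppose that $c>0$. We show that the product of the functions \eqref{eq:ratios} is a unit at the generic point of $X_w$. Their residues are then algebraically dependent over $k(X_w)$, so $c\leq m-1$, a contradiction.

For $\GL_n$, this follows from $\delta_{a,a+n}\sim p^r$. For $\GSp_{2g}$, it follows from Lemma \ref{lem:units}(1) once we know that $\bar w$ preserves $(0,g]$. Since $2c$ indices are moved, the $r_l$ belong to roots with vector parts $\pm\epsilon_i\pm\epsilon_j$ and pairwise disjoint supports $\{i,j\}$. So they commute, and each of these roots is an inversion of $t_\lambda$. Any reordering of the $r_l$ then gives a strictly decreasing chain from $t_\lambda$ to $w$. Therefore every $t_\lambda r_l$ has length $d-1$.

Assume that the affine root $\beta$ of some $r_l$ has vector part $\pm(\epsilon_i+\epsilon_j)$. Let $\beta_i,\beta_j$ be the affine roots with the same constant term and with vector parts $\pm2\epsilon_i$, $\pm2\epsilon_j$. As $\lambda$ is minuscule, they are also inversions of $t_\lambda$, and $r_l\beta_i=-\beta_j$. Now $\ell(t_\lambda)-\ell(t_\lambda r_l)$ is the number of inversions $\gamma$ of $t_\lambda$ for which $-r_l\gamma$ is also an inversion. This number is at least $3$, a contradiction. So all the $\bar r_l$ belong to roots $\epsilon_i-\epsilon_j$, and $\bar w$ preserves $(0,g]$.

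We have proved that $c=0$, so $v$ is the valuation of a component $X_\lambda$ of $N_k$. The image of $D$ in $M$ is closed, is $\cG$-stable, and contains $t_\lambda$. It thus has dimension $d$ by (M1).
\end{proof}

In particular, $M_k^+$ is reduced.

\begin{lem}\label{lem:compare}
For $j\in\Sigma$, the inclusion $\cH_j^+\subseteq\cH_j$ holds over every valuation ring of the function field that contains $W$. It is an equality at every component $D$ of $M_k^+$.
\end{lem}

\begin{proof}
We have $\cH_j=\delta_{aj}\cH_a$, and $\delta_{aj}$ divides both $\delta_{ab}$ and $p^{j-a}$. This gives the inclusion. At $D$ we must show that
\[
v(\delta_{aj})=\min(j-a,\,v(\delta_{ab})).
\]
The element $p$ is a uniformizer at $D$. So $v(\delta_{ab})$ is the dimension of the target of the surjection
\[
(\Lambda_b/\Lambda_a)\otimes k(D)\longrightarrow Q_b/Q_a ,
\]
and $v(\delta_{aj})$ is the dimension of the image of $(\Lambda_j/\Lambda_a)\otimes k(D)$. Since $D$ is stable under $\cG(W)$, the latter dimension does not change when we replace $\Lambda_j$ by a $\cG(W)$-translate.

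For a block, these translates run through all $k$-rational subspaces of $\Lambda_b/\Lambda_a$ of dimension $j-a$. For a self-dual interval, they run through all isotropic or all coisotropic ones, and the kernel of the surjection is Lagrangian. In either case the dimension of the image takes its generic value, which is $\min(j-a,v(\delta_{ab}))$.
\end{proof}

\subsection{The main theorem for arbitrary parahoric level}

Now let $G$ be as in Theorem \ref{thm:B}. Its local model is a product of models of the above kind, extended to $O$. We denote by $M$, $M^+$ and $N$ the corresponding products, and tensor products over $j$ are taken over all factors. These schemes are normal, because their special fibers are reduced and their generic fibers are smooth. Every prime divisor of $M^+$ is still a prime divisor of both $M$ and $N$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
(1) By \eqref{eq:omegaN} and Lemma \ref{lem:compare}, the sheaves $\omega_{M^+}$ and $\bigotimes_j\cH_j^+$ agree in codimension one. Hence
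\begin{equation}\label{eq:omegaplus}
\omega_{M^+}\cong\bigotimes_{j}\cH_j^+ .
\end{equation}
This line bundle is ample relative to $M$. As no divisor is contracted, $M^+=\Proj_M\bigoplus_m\omega_M^{[m]}$.

Let $D$ be any vertical divisorial valuation. By Lemma \ref{lem:compare}, a generator of $\omega_{M^+}$ at the center of $D$ on $M^+$ is a section of $\omega_N$ over the valuation ring of $D$. By \eqref{eq:disc}, the log discrepancy of $D$ for $(M^+,M_k^+)$ is at least its log discrepancy for $(N,N_k)$. The latter is non-negative by Proposition \ref{prop:lc}. This applies over any $O$, so $M^+$ is locally stable.

Let $E'$ be a finite extension of the function field $E$ of $N$. By Proposition \ref{prop:lc}, there is an $E$-linear retraction $E'\to E$ that maps the integral closure of $\cO_N$ into $\cO_N$. It then has the same property at every prime divisor of $M^+$, and so on all of $M^+$ by normality. Thus $M^+$ is globally $+$-regular, hence Cohen--Macaulay. By \eqref{eq:omegaplus} it is Gorenstein. Lemma \ref{lem:descent} transfers all these statements to $\cS^+$.

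(2) The bundle $\cH_j^+$ is a quotient of $\cH_a\oplus\cH_b$, and it equals $\cH_j$ for $j\in J$. So \eqref{eq:omegaplus} presents $\omega_{M^+}$ as a quotient of the pullback of a direct sum $\mathcal{E}$ of line bundles on $M$. On each factor, each summand has the form
\[
\bigotimes_{s\in J\cap\Sigma}\cH_s^{\,n_s},\qquad n_s\geq1,\quad \sum_sn_s=h .
\]
The summands differ from one another by vertical divisors, and $\omega_{M^+}$ is equivariant. So the summands and the presentation are equivariant. By the construction of $M^+$, the resulting map $M^+\to\mathbb{P}(\mathcal{E})$ is finite. After descent, $\omega_{\cS^+}$ is the pullback of $\cO(1)$ under a finite map to the projective bundle of the descent of $\mathcal{E}$. It therefore suffices to show that each summand descends to an ample line bundle.

Such a summand has class $H(y)$ with $y_s=n_s/h$. On factors where $\mu$ is trivial, we choose any positive integers $n_s$ with sum $h$. If $G^{\ad}$ is split, then $\sigma$ fixes every vertex and \eqref{eq:ample} is clear. Now let $p\geq h$. The vertices $s$ and $\sigma^{-1}s$ lie in simplices of the same dimension. If these are points, then $y_s=y_{\sigma^{-1}s}=1$. Otherwise
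\[
p\,n_s\geq h>h-1\geq n_{\sigma^{-1}s}.
\]
So \eqref{eq:ample} holds, and Theorem \ref{thm:ample} finishes the proof.
\end{proof}

\begin{rmk}
Take $\GL_4$, $r=2$ and $J=2\mathbb{Z}$. Near its worst point, $M$ is the scheme of pairs of $2\times2$ matrices with $XY=YX=p$. We blow up $(\det X,p)$. The result is the hypersurface $uv\det T=p$ in the total space of $\cO(-1)^{\oplus4}$ over the line with coordinates $[u:v]$. Here $X=uT$ and $Y=v\operatorname{adj}(T)$. The worst point is thus replaced by a projective line. More generally, $\cS^+\neq\cS$ in all the non-Gorenstein cases of \cite{Pe}.
\end{rmk}

\begin{rmk}\label{rmk:sharp}
Consider a unitary group of signature $(n-1,1)$ at one real place and definite at the others. Let $p$ be odd, and let the level be the stabilizer of an almost self-dual lattice at an inert place with completion $\Qp$. The integral model is semistable, so $\cS^+=\cS$. Its special fiber has components $\mathbb{P}^{n-1}$, which meet the other components along a Fermat hypersurface of degree $p+1$ \cite[\S5.2]{LTXZZ}. On these, $\omega_{\cS}$ restricts to $\cO(p+1-n)$. This is ample only if $p\geq n=h$.
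\end{rmk}

\section{A theorem on the ampleness of automorphic line bundles}\label{sec:ample}

In this section $\cS$ is any Hodge model and $\ff$ is arbitrary. It remains to prove the following theorem.

\begin{thm}\label{thm:ample}
Let $y\in\mathbb{A}$ satisfy $p\,y_s>y_{\sigma^{-1}s}$ for all $s$. Then every equivariant line bundle on $M$ whose class is a positive multiple of $H(y)$ descends to an ample line bundle on $\cS$.
\end{thm}

Ampleness is a numerical property of the restriction to $\cS_k$. Let $Z$ be the perfection of a smooth connected projective curve mapping to $\cS_k$. Vector bundles on $Z$ have degrees in $\mathbb{Z}[1/p]$, and $\sigma^*$ multiplies degrees by $p$.

\begin{lem}\label{lem:char}
The degree on $Z$ of the descent of an equivariant line bundle depends only on its class in $\Pic(M)_{\mathbb{Q}}$.
\end{lem}

\begin{proof}
Two linearizations of a line bundle differ by a character $\chi$ of $\cG_O$. So we must show that the line bundle attached to $\cP$ and $\chi$ has degree $0$. The product $\chi'$ of the Galois conjugates of $\chi$ over $\bQ$ is a character of $\cG$ over some $W(\mathbb{F}_{p^f})$. Modulo the maximal ideal it is a positive power of $\chi$.

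By (H3), $\chi'$ gives a line bundle $\mathcal{N}$ over $W(\cO_Z)$ with $\sigma^{f*}\mathcal{N}[1/p]\cong\mathcal{N}[1/p]$. For a perfect domain $R$, a unit of $W(R)[1/p]$ is a power of $p$ times a unit of $W(R)$. Hence $\sigma^{f*}\mathcal{N}\cong\mathcal{N}$, and $\mathcal{N}/p$ has degree $0$.
\end{proof}

Let $\Lambda'\subset V\otimes\bQ$ be a $\cG$-stable $W$-lattice. By functoriality there is a morphism $M\to\Gr(\Lambda')$. Let $\cF(\Lambda')$ denote the pullback of the tautological subbundle, and also its descent to $\cS$.

\begin{lem}\label{lem:kappa}
There is a rational number $\kappa>0$, independent of $\Lambda'$, such that $\det\cF(\Lambda')$ has class $\kappa H(y')$ for some $y'\in\mathbb{A}$. If $\Lambda'$ is stable under the parahoric group scheme of a vertex $x$ of the polysimplex $\bar\ff$, one can take $y'=x$.
\end{lem}

\begin{proof}
On the generic fiber, $\det\cF(\Lambda')$ and the canonical bundle are given, up to a common sign, by the weights $B_V(\mu,\cdot)$ and $\frac12B_{\ad}(\mu,\cdot)$ of the derived group. Here $B_V$ and $B_{\ad}$ are the trace forms of $V$ and of the adjoint representation. On each geometric simple factor, their ratio is a positive rational number. The ratio is the same on all factors, because $V$ is defined over $\mathbb{Q}$ and $\mathbf{G}^{\ad}$ is $\mathbb{Q}$-simple. This proves the first claim.

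In the second case, $M\to\Gr(\Lambda')$ factors through the local model for $x$. So $\det\cF(\Lambda')$ has degree $0$ on the Schubert curves whose type is not a component of $x$. Now apply (M3).
\end{proof}

Define an affine automorphism $T$ of $\mathbb{A}$ by
\[
T(x)=\Bigl(1-\frac1p\Bigr)\sum_{i\geq0}p^{-i}\sigma^ix,\qquad T^{-1}(y)=\frac{py-\sigma y}{p-1}.
\]

\begin{prop}\label{prop:nef}
For every vertex $x$ of $\bar\ff$, the class $H(T(x))$ descends to a nef class on $\cS_k$.
\end{prop}

\begin{proof}
Choose $f$ with $\sigma^fx=x$. Choose a lattice $\Lambda'$, defined over $W(\mathbb{F}_{p^f})$, that is stable under the parahoric group scheme of $x$. By Lemma \ref{lem:kappa}, $\det\cF(\sigma^i\Lambda')$ has class $\kappa H(\sigma^ix)$. Let $d_i$ be its degree on $Z$. We must show that $\sum_{i\geq0}p^{-i}d_i\geq0$.

Twisting $\sigma^i\Lambda'$ by the torsor of (H3), we get a vector bundle $\bD(\sigma^i\Lambda')$ over $W(\cO_Z)$. The statement on the relative position means that Frobenius carries the preimage of $\cF(\sigma^i\Lambda')$ onto $p\,\bD(\sigma^{i+1}\Lambda')$. So we have exact sequences
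\[
0\to\sigma^*\bD(\sigma^i\Lambda')\xrightarrow{\ \varphi\ }\bD(\sigma^{i+1}\Lambda')\to\sigma^*\cF(\sigma^i\Lambda')\to0 .
\]
Put $\bD=\bD(\Lambda')$. Let $m$ be a positive multiple of $f$, and let $\bD'\subset\bD$ be the image of $\varphi^m$. Then $\bD/\bD'$ is killed by $p^m$. It has a filtration whose graded pieces are the vector bundles $\sigma^{(m-i)*}\cF(\sigma^i\Lambda')$ on $Z$, for $0\leq i<m$. Their total degree is
\begin{equation}\label{eq:first}
p^m\sum_{i=0}^{m-1}p^{-i}d_i .
\end{equation}

We construct a second filtration. Put $\bD_0=\bD$. Let $\bD_{i+1}\subset\bD_i$ be the preimage of the saturation of the image of $\bD'$ in $\bD_i/p\bD_i$. This saturation is a subbundle, since it can be formed on a smooth curve whose perfection is $Z$. So each $\bD_i$ is a vector bundle over $W(\cO_Z)$, and each $\bD_i/\bD_{i+1}$ is a vector bundle on $Z$.

We have $\bD_i\supseteq p^i\bD+\bD'$, with equality at the generic point. In particular $\bD_m=\bD'$ at the generic point. This equality holds everywhere, because $\bD/\bD'$ is an iterated extension of vector bundles on $Z$. Moreover, multiplication by $p^i$ induces a generically surjective map
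\[
\bD/p\bD\longrightarrow\bD_i/\bD_{i+1}.
\]
Choose a line bundle $\mathcal{A}$ on $Z$ of positive degree such that $(\bD/p\bD)\otimes\mathcal{A}$ is globally generated. Then $(\bD_i/\bD_{i+1})\otimes\mathcal{A}$ is generically generated by global sections. Hence
\[
\deg(\bD_i/\bD_{i+1})\geq-C,\qquad C=\dim V\cdot\deg\mathcal{A},
\]
and $C$ does not depend on $i$ or $m$.

By \cite[Thm.\ 5.7]{BS}, the product of the determinants of the graded pieces is the same for any two finite filtrations of $\bD/\bD'$ whose graded pieces are vector bundles on $Z$. So \eqref{eq:first} is at least $-Cm$. Dividing by $p^m$ and letting $m\to\infty$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ample}]
By Proposition \ref{prop:nef} and convexity, $H(y')$ descends to a nef class for every $y'\in T(\ff)\cap\mathbb{A}$. This is an open subset of $\mathbb{A}$, and the hypothesis says precisely that it contains $y$.

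The determinant of the Hodge bundle of $A$ is ample on $\cS$, by (H1) and \cite{MB}. By Lemma \ref{lem:kappa}, its class is $\kappa H(y_0)$ for some $y_0\in\mathbb{A}$. For small rational $\varepsilon>0$ we can write $y=(1-\varepsilon)y'+\varepsilon y_0$ with $y'\in T(\ff)$. So $H(y)$ descends to the sum of a nef class and an ample class on $\cS_k$. By Lemma \ref{lem:char}, the given line bundle is ample on $\cS_k$, and hence on $\cS$.
\end{proof}

\end{document}
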